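\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Gt}{\tilde{\mathbf{G}}}
\newcommand{\Levi}{\mathbf{L}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
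\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}

\title[Morita invariance of Brauer categories]{On the Morita invariance of Brauer categories of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a block of an arbitrary finite group which is Morita equivalent to an $\ell$-block of a finite group of Lie type has the same defect group and the same Brauer category. Here $\ell$ is an odd good prime different from the defining characteristic, subject to the usual restrictions in types $A$ and ${}^3D_4$. No hypothesis is made on the source of the bimodule, and a stable equivalence of Morita type suffices.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\G$ be a connected reductive group in characteristic $p$ and let $F$ be the Frobenius endomorphism of an $\mathbb{F}_q$-structure on $\G$. Let $k$ be an algebraically closed field of characteristic $\ell\neq p$. Bonnaf\'e, Dat and Rouquier \cite[Theorem 7.7]{BDR} construct Morita equivalences between blocks of $k\G^F$ and blocks of certain subgroups, under an extension hypothesis which is studied by Ruhstorfer in \cite{Ru}. They also show that corresponding blocks have the same defect group and the same Brauer category. For this they lift the Morita equivalence to a splendid Rickard equivalence, using the geometry of Deligne--Lusztig varieties.

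Such an additional argument is needed because a Morita equivalence is not known to preserve local structure. Whether a block algebra determines its defect group and its Brauer category is an old problem. Puig \cite{Pu2} gave a positive answer for equivalences with endopermutation source. Over a discrete valuation ring of characteristic zero he also settled the case of nilpotent blocks, extending the theorem of Roggenkamp and Scott \cite{RS} on $\ell$-groups. Over $k$ the answer is negative for $\ell=2$, see \cite{GMR}. The question arises again for the equivalences of Eteve \cite{Et1,Et2}, which are obtained from categorical traces and come without an explicit bimodule.

The purpose of this paper is to solve the problem when one of the two blocks belongs to a finite group of Lie type and the other is arbitrary. We regard the Brauer category of a block as a fusion system on a defect group. In Definition \ref{lin} we single out the fusion systems \emph{of linear type}. They turn out to be those in which the centralizer of the central elements of order $\ell$ is the fusion system of a product of groups $\GL_{n_i}(q_i)$ with $q_i\equiv 1 \bmod \ell$.

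\begin{proposition}\label{inv}
Let $\ell$ be odd and let $B$ and $B'$ be block algebras of finite groups over $k$ which are stably equivalent of Morita type. If the fusion system of $B$ is of linear type, then $B$ and $B'$ have isomorphic defect groups and isomorphic fusion systems.
\end{proposition}

The proof has two parts. We first show that a fusion system of linear type is determined by the normalizer of its torus. This is a finite analogue of the corresponding theorem for $\ell$-compact groups \cite{AGMV}. We then recover the torus and the Weyl group from the Hochschild cohomology ring. The idea of obtaining a Weyl group as a Galois group over a cohomology ring also comes from topology, see \cite{DMW}. The argument there uses Steenrod operations, which a Morita equivalence need not respect. We use ramification in codimension one instead.

We then check that blocks of groups of Lie type are of linear type and obtain the following.

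\begin{theorem}\label{final}
Let $\ell\neq p$ be odd. Suppose that either $\G=\GL_n$, or that $\G$ is simple, $\ell$ is good for $\G$, $\ell\nmid|\Z(\G_{\mathrm{sc}})^F|$, and $\ell\neq 3$ if $\G^F$ has type ${}^3D_4$. Let $B$ be a block of $k\G^F$ and let $B'$ be a block of any finite group. If $B$ and $B'$ are Morita equivalent, derived equivalent, or stably equivalent of Morita type, then their defect groups are isomorphic and their Brauer categories are equivalent.
\end{theorem}

Equivalences over a discrete valuation ring with residue field $k$ are covered by reduction. We do not claim that the equivalence of Brauer categories is induced by the given bimodule. Nor do we settle the problem for the excluded primes or for arbitrary pairs of blocks.

\section*{Notation}

Throughout, $\ell$ is odd and all fusion systems are saturated. We refer to \cite{AKO} for fusion systems and Brauer pairs. For an $\ell$-group $P$ we write $\Omega_a(P)$ for the subgroup generated by the elements of order at most $\ell^a$, and $\Omega(P)=\Omega_1(P)$.

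A \emph{Young pair} consists of a group $T=\prod_i T_i$ with $T_i=(C_{m_i})^{n_i}$, where each $m_i>1$ is a power of $\ell$, together with the group $\prod_i\fS_{n_i}$ permuting the coordinates. If $(T,Y)$ is a Young pair and $E\leq T$, then $(T,\C_Y(E))$ is again a Young pair. The first and second integral homology groups of a product of symmetric groups are $2$-groups. Hence its first and second cohomology groups with coefficients in a trivial module of $\ell$-power order vanish.

Cohomology has coefficients in $k$ unless stated otherwise. For $E$ elementary abelian put $E_k=k\otimes E$. The quotient of $H^*(E)$ by its nilradical is the ring $k[E_k]$ of polynomial functions on $E_k$. We say that $v\in E_k$ \emph{generates} $E$ if $v\notin E'_k$ for all $E'<E$. By \cite{Qu}, the maximal ideals of $H^*(G)$, for a finite group $G$, correspond to the conjugacy classes of pairs $(E,v)$ with $v$ generating $E$.

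For a block algebra $B=kGb$ we identify $\HH^*(B)$ with $H^*(G,B)$, where $G$ acts by conjugation. We denote by $X(B)$ its maximal ideal spectrum. For $x\in X(B)$ let $\cR_x(B)$ be the completion at $x$ of the quotient of $\HH^*(B)$ by the ideal generated by the elements of odd degree. The homogeneous maximal ideal is denoted by $0$.

Derived equivalent blocks are stably equivalent of Morita type \cite{Ri}. We use only two invariants of such stable equivalences. The first is the cokernel of the Cartan matrix, whose exponent is the order of a defect group. The second is the graded algebra $\HH^*(B)$ modulo the projective centre, see \cite{KLZ}. The projective centre is an ideal concentrated in degree $0$. So for blocks of positive defect this quotient determines $X(B)$ and the rings $\cR_x(B)$ for $x\neq 0$.

\section*{Fusion systems of linear type}

\begin{definition}\label{lin}
Let $\cF$ be a fusion system on an $\ell$-group $D$ and put $Z=\Omega(\Z(D))$. We say that $\cF$ is \emph{of linear type} if $D$ has an abelian normal subgroup $T=\C_D(T)$, called the \emph{torus}, such that the following hold with $W=\Aut_\cF(T)$.
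\begin{enumerate}
\item[(a)] Every elementary abelian subgroup of $D$ is $\cF$-conjugate to a subgroup of $T$.
\item[(b)] The pair $(T,\C_W(Z))$ is a Young pair.
\end{enumerate}
\end{definition}

Every fusion system on an abelian group is of linear type. So is the fusion system of $\GL_n(\varepsilon q)$ when $\varepsilon=\pm1$ and $\ell\mid q-\varepsilon$, since its elementary abelian $\ell$-subgroups can be diagonalized. Here $\GL_n(-q)$ is the unitary group. Products of systems of linear type are of linear type.

In this section $\cF$ is of linear type. We put $V=\Omega(T)$ and $Q=D/T$. Then $Q$ is a Sylow $\ell$-subgroup of $W$ contained in $\C_W(Z)$, and $Z=\C_V(Q)$. It follows that $Q$ is transitive on the coordinates of each $T_i$ in (b), so that the $n_i$ are powers of $\ell$.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item[(i)] We have $\C_D(V)=T$, and $W$ acts on $V$ faithfully and without transvections.
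\item[(ii)] The subgroup $T$ is weakly closed, and every morphism between subgroups of $T$ is induced by $W$. Every fully centralized elementary abelian subgroup $E$ lies in $T$, and $\C_\cF(E)$ again satisfies {\rm(a)}.
\item[(iii)] One can identify $D$ with $T\rtimes Q$ so that $\N_\cF(T)$ is the fusion system of $T\rtimes W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A non-trivial element of $Q$ has a cycle of length at least $\ell$ on the coordinates. Its fixed space on $V$ therefore has codimension at least $\ell-1\geq2$. The claims follow, because $\C_W(V)$ is an $\ell$-group and transvections have order $\ell$.

(ii) Let $E\not\leq T$ be elementary abelian, with orbits of lengths $\ell^{a_j}$ on the coordinates. Its rank is at most $\sum_j(1+a_j)$, which is smaller than the rank $\sum_j\ell^{a_j}$ of $V$. Hence $V$ and $T=\C_D(V)$ are weakly closed. An isomorphism from a subgroup of $T$ onto a fully centralized subgroup extends to $T$, so it is induced by $W$. This gives the next two claims. Finally, let $E_1\leq\C_D(E)$ be elementary abelian and choose a morphism $\varphi:EE_1\to T$. If $w\in W$ induces $\varphi|_E$, then $w^{-1}\varphi$ belongs to $\C_\cF(E)$.

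(iii) The system $\N_\cF(T)$ is constrained, so it is realized by an extension of $W$ by $T$, see \cite[Theorem III.5.10]{AKO}. By Shapiro's lemma $H^2(\C_W(Z),T)=0$. As $\C_W(Z)$ has index prime to $\ell$ in $W$, the extension splits.
\end{proof}

For $R\leq D$ put $E_R=\Omega(\Z(R))$. Each $\cF$-conjugacy class of subgroups contains a fully normalized $R$ for which $E_R$ is fully centralized. To see this, start with any fully normalized $R$ and apply a morphism defined on $\N_D(E_R)\geq\N_D(R)$ which makes $E_R$ fully normalized.

\begin{lemma}\label{gen}
Choose such a representative $R$ in each class of essential subgroups. Then $\cF$ is generated by $\N_\cF(T)$ and the groups $K_R=O^{\ell'}(\C_{\Aut_\cF(R)}(E_R))$ for the representatives with $T\not\leq R$. In particular, $\cF$ is generated by $\N_\cF(T)$ and $\C_\cF(Z)$.
\end{lemma}

\begin{proof}
We use the Alperin--Goldschmidt theorem and downward induction on $|R|$. It suffices to generate $\Aut_\cF(R)$ by the given morphisms and by morphisms which extend to larger subgroups. If $T\leq R$, then $\Aut_\cF(R)$ lies in $\N_\cF(T)$.

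Let $T\not\leq R$. The group $S=\C_{\Aut_D(R)}(E_R)$ is a Sylow subgroup of the normal subgroup $K_R$. By the Frattini argument $\Aut_\cF(R)$ is generated by $K_R$ and the normalizer of $S$. The elements of this normalizer extend to $\N_D(R)\cap\C_D(E_R)$. Since $E_R\leq T$, this group contains $R\N_T(R)>R$. The last claim holds because $Z\leq E_R$.
\end{proof}

We will use the following theorem of Benson, Grodal and Henke \cite[Theorem B]{BGH}: for odd $\ell$, two fusion systems on the same $\ell$-group, one contained in the other, are equal if they have the same morphisms between elementary abelian subgroups.

\begin{proposition}\label{unique}
Let $\cF$ and $\cF'$ be fusion systems of linear type on $D$ with the same torus $T$. If $\N_\cF(T)=\N_{\cF'}(T)$, then $\cF=\cF'$. Moreover, $\C_\cF(Z)$ is the fusion system of $\prod_i\GL_{n_i}(q_i)$, where $q_i$ is any prime power with $(q_i-1)_\ell=m_i$.
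\end{proposition}

\begin{proof}
We argue by induction on $|W|$. By Lemma \ref{gen} we may replace both systems by the centralizers of $Z$. Then $(T,W)$ is a Young pair and $Z=\C_V(W)$. Embed $T\rtimes W$ in $\prod_i\GL_{n_i}(q_i)$ by monomial matrices, and let $\cG$ be the resulting fusion system on $D$. It is of linear type with $\N_\cG(T)=\N_\cF(T)$. It is enough to prove $\cF=\cG$.

If one of $\cF$ and $\cG$ contains the other, then by (a) and Lemma \ref{basic}(ii) they agree on elementary abelian subgroups, and so they are equal. Thus one inclusion suffices. The case $W=1$ is trivial.

\medskip\noindent
\textbf{Case 1:} Assume that $W=\fS_\ell$.

Write $D=D_1\times T_0$ with $D_1=C_{m_1}\wr C_\ell$ and $T_0$ abelian. Let $\chi$ be the Brauer character of $D$ afforded by the natural module of $\GL_\ell(q_1)$, and let $z\in D_1$ be a scalar of order $\ell$. If $x\in D\setminus T$, then $\chi(x)=0$ and $x$ is $T$-conjugate to $xz$. Suppose that $y\in T$ is $\cF$-conjugate to $x$. As $z$ is central in $\cF$, the elements $y$ and $yz$ are $\cF$-conjugate, hence $W$-conjugate, and so $\chi(y)=0$. Thus $\chi$ is $\cF$-stable, and so is $\det\chi$.

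The focal subgroup of $\N_\cF(T)$ is $D_0=D_1\cap\ker(\det\chi)$. Hence that of $\cF$ is $D_0\times T_0'$ for some $T_0'\leq T_0$. The transfer $D\to D/[D,D]$ along a characteristic biset of $\cF$ (see \cite[Proposition 5.5]{BLO}) kills the focal subgroup. On elements central in $\cF$ it is a power map with exponent prime to $\ell$. Therefore $\Omega(T_0')\leq[D,D]$, which forces $T_0'=1$.

It follows that every morphism of $\cF$ preserves the natural representation of each factor $\GL_{n_i}(q_i)$ up to isomorphism. This means that $\cF\subseteq\cG$.

\medskip\noindent
\textbf{Case 2:} Assume that $W$ is neither trivial nor $\fS_\ell$.

For a subgroup $E\leq V$, being fully centralized depends only on the normalizer of $T$. If $E>Z$ is fully centralized, then $\C_W(E)<W$, and by induction
\begin{equation}\label{cent}
\C_\cF(E)=\C_\cG(E).
\end{equation}
We apply Lemma \ref{gen} to $\cG$ in order to prove $\cG\subseteq\cF$. By \eqref{cent}, only the essential subgroups $R$ with $T\not\leq R$ and $E_R=Z$ need attention.

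By \cite[Section 4]{AF}, a centric radical subgroup with cyclic centre in the fusion system of $\GL_{n_i}(q_i)$ is conjugate to a group
$$(C_{m_i}\circ\ell_+^{1+2\gamma})\wr A_1\wr\dots\wr A_t,$$
where $A_s$ is elementary abelian of rank $c_s$ and acts regularly. Its outer automizer is $\operatorname{Sp}_{2\gamma}(\ell)\times\prod_s\GL_{c_s}(\ell)$. Our $R$ is a product of such groups, one for each $i$. Since $T\not\leq R$, some factor has $\gamma>0$. Since the outer automizer of $R$ has a strongly $\ell$-embedded subgroup, this factor is unique, it has $\gamma=1$, and all $c_s$ equal $1$. So we may take
$$R=(\Gamma\wr P)\times\prod_{i\neq j}D_i .$$
Here $\Gamma=C_{m_j}\circ\ell_+^{1+2}\leq C_{m_j}\wr C_\ell$, the group $P$ is a Sylow subgroup of $\fS_{n_j/\ell}$, and $D_i=D\cap\GL_{n_i}(q_i)$. This $R$ is fully normalized, because its outer automizer has Sylow subgroups of order $\ell$. The group $K_R$ is generated by $\Aut_D(R)$ and the automorphisms $\alpha$ obtained by letting an $\ell'$-element of $\N_{\GL_\ell(q_j)}(\Gamma)$ act diagonally on $\Gamma\wr P$. We show that each such $\alpha$ lies in $\cF$.

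Put $R_0=\Gamma^{n_j/\ell}\times\prod_{i\neq j}T_i$ and $E=E_{R_0}$. Then $E$ is normal in $D$, and $E>Z$ by the assumption on $W$. By \eqref{cent} the restriction $\alpha|_{R_0}$ lies in $\cF$. Also $R_0$ is centric in $\C_\cF(E)$ and hence in $\cF$. So $\alpha|_{R_0}$ extends to a morphism $\alpha':R\to D$ of $\cF$.

Since $\C_D(R_0)=\Z(R_0)$, we have $\alpha'=\alpha\beta$, where $\beta(x)=c(xR_0)x$ for a cocycle $c:R/R_0\to\Z(R_0)$. The automorphism $\beta$ has $\ell$-power order. It commutes with $\alpha$, because $\alpha$ is trivial on $R/R_0$ and on $\Z(R_0)$. Hence $\alpha$ is a power of $\alpha'$ and lies in $\cF$.
\end{proof}

\section*{Computations in Hochschild cohomology}

Let $B=kGb$ be any block, with maximal Brauer pair $(D,e_D)$ and fusion system $\cF$. For $P\leq D$ let $(P,e_P)$ be the Brauer pair contained in $(D,e_D)$.

Let $P$ be abelian and $E=\Omega(P)$. The restriction map $H^*(P)\to k[E_k]$ is surjective, since characters of $E$ extend to $P$. By the Mackey formula it kills the transfers from proper subgroups of $P$. These transfers form an ideal of $H^*(P,kG)$, which contains the summands belonging to the non-trivial $P$-orbits on $G$. Restricting to $P$, applying the Brauer map and multiplying by $e_P$ therefore gives a homomorphism of graded algebras
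$$\pi_P:\HH^*(B)\longrightarrow k[E_k]\otimes\Z(k\C_G(P)e_P).$$
In particular, $\pi_E$ defines a finite morphism $E_k\to X(B)$. These morphisms are compatible with inclusion and conjugation of Brauer pairs.

The next lemma is a completed form of the Quillen stratification of a block, which is due to Linckelmann \cite{Li1,Li2}.

\begin{lemma}\label{points}
The maps $E_k\to X(B)$ induce a bijection between $X(B)$ and the set of $\cF$-classes of pairs $(E,v)$ with $v$ generating $E$. If $x$ corresponds to $(E,v)$, then $\cR_x(B)\cong\cR_0(k\C_G(E)e_E)$.
\end{lemma}

\begin{proof}
Let $v$ generate $E\leq G$, put $C=\C_G(E)$, and let $M$ be a finite-dimensional $kG$-module. Complete at the point of $H^*(G)$ given by $v$. Then $H^*(C,M)$ splits as a sum over the points of $H^*(C)$ above it. We claim that restriction to the summand of $v$ gives an isomorphism
$$H^*(G,M)^\wedge_v\cong H^*(C,M)^\wedge_v.$$

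Consider the Mackey formula for $\res\circ\tr$. The double coset of $g$ contributes to the component from $v$ to $v$ only if $g$ fixes the pair $(E,v)$, that is, only if $g\in C$. So this component is the identity, which proves surjectivity. Let $\epsilon$ be the idempotent of the summand $H^*(C)^\wedge_v$. By the same computation $\tr(\epsilon)$ is a unit. The formula $\tr(\epsilon\res(y))=\tr(\epsilon)y$ now proves injectivity.

Take $M=kG$. The stabilizers in $C$ of the elements of $G\setminus C$ do not contain $E$, so these elements contribute nothing at $v$. We obtain an isomorphism of algebras
$$\HH^*(B)^\wedge_v\cong\prod_e\HH^*(kCe)^\wedge_v,$$
where $(E,e)$ runs over the Brauer pairs of $b$.

Since $E$ is central in $C$, the multiplication $E\times C\to C$ induces a coaction $\HH^*(kCe)\to H^*(E)\otimes\HH^*(kCe)$. Evaluation at $v$ gives an algebra automorphism preserving the parity of degrees, whose inverse is evaluation at $-v$. It identifies the completion at $v$ with the completion at $0$, which is a local ring. Both claims follow.
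\end{proof}

By Lemma \ref{points}, the variety $X(B)$ is irreducible if and only if some elementary abelian subgroup $V\leq D$ contains an $\cF$-conjugate of every other one. \emph{We assume this for the rest of the section.} We choose $V$ fully normalized and put $T=\C_D(V)$ and $S=k[V_k]$. We fix a vector $v$ generating $V$, with image $x\in X(B)$. The points $x$ obtained in this way include a dense open subset of $X(B)$.

\begin{lemma}\label{ci}
The ring $\cR_x(B)$ is a complete intersection if and only if $T$ is abelian. In that case it is isomorphic to $S^\wedge_v\otimes kT$.
\end{lemma}

\begin{proof}
We have $\Omega(T)=V$, since $V$ has maximal rank. As $\ell$ is odd, an $\ell'$-automorphism of an $\ell$-group which fixes all elements of order $\ell$ is trivial. Hence the block $k\C_G(V)e_V$, whose fusion system is $\C_\cF(V)$, is nilpotent with defect group $T$. It is Morita equivalent to $kT$ by \cite{Pu1}, so $\cR_x(B)\cong\cR_0(kT)$. If $T$ is abelian, then $\HH^*(kT)=H^*(T)\otimes kT$, and the ring has the stated form.

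Conversely, suppose that $\cR_0(kT)$ is a complete intersection. The degree zero part $\Z(kT)$ is an algebra retract of it. A local ring $R$ with residue field $k$ is a complete intersection exactly when the Andr\'e--Quillen group $H_3(R,k,k)$ vanishes \cite{An}, and this condition passes to retracts. Thus $\Z(kT)$ is self-injective.

This forces $T$ to be abelian, as in \cite{OT}. Indeed, the dual module $kT/[kT,kT]$ is then cyclic over $\Z(kT)$, and the augmentation shows that it is generated by $1$. But the non-central class sums map to zero in it. So every conjugacy class of $T$ is central.
\end{proof}

Suppose now that $T$ is abelian. Then $T$ is centric, so $\Z(k\C_G(T)e_T)\cong kT$. Restriction identifies $W=\Aut_\cF(T)$ with $\Aut_\cF(V)$. We consider the graded algebra
$$A=\pi_T(\HH^*(B))\subseteq(S\otimes kT)^W$$
and the homogeneous ideal $\mathfrak{t}=\tr_1^W(S)$ of $S^W$. A point of $V_k$ is a zero of $\mathfrak{t}$ if and only if its stabilizer in $W$ has order divisible by $\ell$.

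\begin{lemma}\label{image}
We have $\mathfrak{t}\subseteq A$, and $A_f=(S\otimes kT)^W_f$ for every $f\in\mathfrak{t}$. The map $\pi_T$ induces an isomorphism $\cR_x(B)\cong S^\wedge_v\otimes kT$. In particular, $\ker\pi_T$ is the kernel of $\HH^*(B)\to\cR_x(B)$.
\end{lemma}

\begin{proof}
The block $e_T$ has defect group $T$, so there is $a\in k\C_G(T)e_T$ with $\tr_T^{\C_G(T)}(a)=e_T$. Lift $y\in S\otimes kT$ to $\tilde y\in H^*(T)\otimes kT$. In the Mackey formula for $\pi_T(b\tr_T^G(\tilde ya))$ only the elements of $\N_G(T,e_T)$ contribute, and the result is $\tr_1^W(y)$. So $A$ contains $\tr_1^W(S\otimes kT)$, which proves the first claim.

The stabilizer of $v$ is trivial. Hence $\pi_T$ induces a surjection $\cR_x(B)\to S^\wedge_v\otimes kT$. By Lemma \ref{ci} these noetherian rings are isomorphic, so the surjection is bijective.
\end{proof}

Let $J$ be the radical of $kT$ and put $U=J/J^2=k\otimes T$. Let $U_a\subseteq U$ be the span of the image of $\Omega_a(T)$. Filter $A$ by the ideals $A^j=A\cap(S\otimes J^j)$. The ring $S^W$ is finite and birational over $A/A^1$, so it is the normalization of $A/A^1$. After inverting $f\in\mathfrak{t}$, taking $W$-invariants of equivariant $S$-modules is exact. Therefore
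\begin{equation}\label{gr}
(A^j/A^{j+1})_f=(S\otimes\Sym^jU)^W_f\qquad\text{for }0\leq j<\ell .
\end{equation}

These objects can be read off from Hochschild cohomology. If $\mathfrak{n}$ is the nilradical of $\cR_x(B)$, then $A^j$ is the preimage of $\mathfrak{n}^j$. The elements $y\in S^\wedge_v\otimes kT$ with $y^{\ell^a}=0$ form the ideal generated by the $t-1$ with $t\in\Omega_a(T)$. So an element of $A^1/A^2$ lies in $S\otimes U_a$ if and only if its image in $\mathfrak{n}/\mathfrak{n}^2$ is represented by such a $y$.

\section*{Recovering the Weyl group}

Let $B$ and $B'$ be blocks of positive defect which are stably equivalent of Morita type. Objects attached to $B'$ carry a prime.

\begin{proposition}\label{weyl}
Suppose that $X(B)$ is irreducible, that $T$ is abelian, and that $W$ contains no transvection of $V$. Then $X(B')$ is irreducible and $T'$ is abelian. Moreover, there are compatible isomorphisms $W\cong W'$ and $T/T^\ell\cong T'/T'^\ell$, the second of which matches the images of $\Omega_a(T)$ and $\Omega_a(T')$ for all $a$.
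\end{proposition}

\begin{proof}
We have $X(B)\cong X(B')$. Choose a point $x$ which comes from a generating vector on both sides. Lemma \ref{ci} shows that $T'$ is abelian. By Lemma \ref{image} we obtain a graded isomorphism $\phi:A\to A'$, and it respects the filtrations. We use it to identify $S^W$ and $S'^{W'}$ with one graded ring $P$.

Let $\fp$ be a prime of height one of $P$. Let $H\subseteq V_k$ be an irreducible hypersurface above $\fp$ and let $I\leq W$ be its pointwise stabilizer. Define $H'$ and $I'$ in the same way. If $I\neq1$, then $H$ is a hyperplane defined over $\mathbb{F}_\ell$. By hypothesis $I$ is cyclic of order dividing $\ell-1$.

\medskip\noindent
\textbf{Step 1:} If $\ell\nmid|I'|$, then $|I|=|I'|$.

Neither $\mathfrak{t}$ nor $\mathfrak{t}'$ is contained in $\fp$. By \eqref{gr}, for $1\leq j<\ell$ the isomorphism $\phi$ identifies the multiplication map
$$\mu_j:\Sym^j\big((S\otimes U)^W_\fp\big)\longrightarrow(S\otimes\Sym^jU)^W_\fp$$
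with the corresponding map for $B'$. Surjectivity can be tested after completion at a general point $h\in H$, where the target becomes $(S^\wedge_h\otimes\Sym^jU)^I$.

If $I=1$, all $\mu_j$ are surjective. Let $|I|=e>1$ and let $\xi$ be a linear form defining $H$. The modules $U$ and $V_k$ have the same composition factors. So $U=ku\oplus U^I$, where $\xi u$ is $I$-invariant. Over $(S_h^\wedge)^I$, the target is spanned by the elements $\xi^{\bar a}u^ay$, where $0\leq a\leq j$, $y\in\Sym^{j-a}(U^I)$, and $\bar a$ is the least non-negative residue of $a$ modulo $e$. The image of $\mu_j$ is spanned by the elements $\xi^au^ay$. Thus $e$ is the least $j$ for which $\mu_j$ is not surjective. The same description holds for $I'$, and both orders are less than $\ell$.

\medskip\noindent
\textbf{Step 2:} The order of $I'$ is always prime to $\ell$.

Let $e_\fp$ and $d_\fp$ be the ramification index and the exponent of the different of $S/P$ above $\fp$. Define $e'_\fp$ and $d'_\fp$ using $S'/P$. Then $d_\fp/e_\fp=1-1/|I|<1$. If $\ell\nmid|I'|$, Step 1 gives $d'_\fp/e'_\fp=d_\fp/e_\fp$. If $\ell\mid|I'|$, then $\mathfrak{t}'\subseteq\fp$. In this case $\fp^{-1}S'_\fp$ lies in the inverse different, so $d'_\fp/e'_\fp\geq1$.

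Only homogeneous primes ramify. Give linear forms degree $1$. For homogeneous $\fp$, some multiple $n\fp$ is the divisor of a homogeneous element $g\in P$, as one sees by taking a norm. Put $\deg\fp=\deg(g)/n>0$. The different of $S/P$ then has degree
$$\delta=\sum_\fp\frac{d_\fp}{e_\fp}\deg\fp,$$
and similarly for $S'/P$. By the ramification formula of Benson and Crawley-Boevey \cite{BCB}, the Hilbert series of $P$ has the expansion
$$\frac1{|W|}\Big(\frac1{(1-t)^r}+\frac{\delta/2}{(1-t)^{r-1}}+\cdots\Big)$$
at $t=1$, where $r=\dim P$. The same formula holds for $S'$, so $\delta=\delta'$. Comparing the two sums term by term excludes $\ell\mid|I'|$.

\medskip\noindent
\textbf{Step 3:} The graded $P$-algebras $S$ and $S'$ are isomorphic.

Choose a minimal prime of $S\otimes_PS'$ lying over the zero ideal of $P$. It is homogeneous. The normalization $\tilde S$ of the quotient is a non-negatively graded domain with degree zero part $k$, and it is finite over both $S$ and $S'$.

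By Steps 1 and 2, the extensions $S/P$ and $S'/P$ are tamely ramified in codimension one, with the same indices. By Abhyankar's lemma $\tilde S/S$ is unramified in codimension one. By purity of the branch locus it is \'etale. There is only one point of $\tilde S$ above the origin, so $\tilde S=S$. In the same way $\tilde S=S'$.

We identify $S$ with $S'$. Then $W=W'$, as both are the Galois group of the fraction field $L$ of $S$ over that of $P$.

\medskip\noindent
\textbf{Step 4:} The filtered $kW$-modules $U$ and $U'$ are isomorphic.

By \eqref{gr} and Galois descent, the map induced by $\phi$ on $A^1/A^2$ extends to a $W$-equivariant $L$-linear isomorphism $\Phi:L\otimes U\to L\otimes U'$. It maps $L\otimes U_a$ onto $L\otimes U'_a$. Its matrix entries are homogeneous rational functions of degree $0$. Since $\phi$ is multiplicative, it induces $\Sym^j\Phi$ on $A^j/A^{j+1}$ for $j<\ell$.

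Let $H$ be any irreducible hypersurface of $V_k$, with general point $h$ and pointwise stabilizer $I$ of order $e<\ell$. If $u\in U$ is an eigenvector of $I$, then $u^e\in(S_h^\wedge\otimes\Sym^eU)^I$. By \eqref{gr} its image $\Phi(u)^e$ is regular at $h$. Hence $\Phi(u)$ has no pole along $H$. The eigenvectors span $U$, so the entries of $\Phi$ have no poles at all. Being of degree $0$, they are constant.

Thus $\Phi$ restricts to an isomorphism of filtered $kW$-modules $U\cong U'$. By the Noether--Deuring theorem there is such an isomorphism over $\mathbb{F}_\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inv}]
We know that $|D|=|D'|$, and we may assume $D\neq1$. By (a) and Lemma \ref{basic}(i), Proposition \ref{weyl} applies to $B$, with $T$ the torus of $\cF$. Identify $W$ with $W'$ and let $\bar\psi:T/T^\ell\to T'/T'^\ell$ be the isomorphism it provides. The filtrations determine the invariants of $T$ and $T'$ as abelian groups, so $|T|=|T'|$.

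We lift $\bar\psi$ to a $W$-isomorphism $T\to T'$; a similar lifting argument is used in \cite{OR}. Let $Y=\C_W(Z)=\prod_i\fS_{n_i}$. Let $t_i$ generate the first coordinate of $T_i$, let $\ell^a=m_i$ be its order, and let $Y_i$ be its stabilizer in $Y$. Then $\bar\psi(t_i)$ is a $Y_i$-fixed element in the image of $\Omega_a(T')$. The obstruction to lifting it to a $Y_i$-fixed element of $\Omega_a(T')$ lies in $H^1(Y_i,\Omega_a(T'^\ell))$.

Using the power maps, we can filter $\Omega_a(T'^\ell)$ so that each factor is a graded piece of the filtration of $T'/T'^\ell$. Via $\bar\psi$, these pieces are sums of natural permutation modules of the groups $\fS_{n_j}$. The obstruction group therefore vanishes by Shapiro's lemma. The lifts of the elements $\bar\psi(t_i)$ define a $Y$-homomorphism $T\to T'$ which lifts $\bar\psi$. Since $\ell\nmid[W:Y]$, averaging gives a $W$-equivariant lift. It is surjective by Nakayama's lemma, hence bijective.

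As $V'$ is fully normalized, $\N_{D'}(V')$ has order $|T'||W'|_\ell=|D|=|D'|$. So $V'$ and $T'$ are normal in $D'$. After conjugating in $W$, we may assume that $D'/T'$ corresponds to $Q$. Then $\cF'$ satisfies (b), and it satisfies (a) because $X(B')$ is irreducible. By Lemma \ref{basic}(iii) we can identify $D$ with $D'$ so that $\N_\cF(T)=\N_{\cF'}(T)$. Proposition \ref{unique} now gives $\cF=\cF'$.
\end{proof}

\section*{Proof of the theorem for finite reductive groups}

It remains to show that the blocks in Theorem \ref{final} are of linear type, by which we mean that their fusion systems are. We begin with the operations which preserve this property.

\begin{lemma}\label{ops}
Let $\cF$ be a fusion system on $D$ and put $Z=\Omega(\Z(D))$. Each of the following systems is of linear type if and only if $\cF$ is:
\begin{enumerate}
\item[(i)] the centralizer $\C_\cF(Z)$;
\item[(ii)] the product of $\cF$ with the fusion system of an abelian $\ell$-group;
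\item[(iii)] any subsystem of index prime to $\ell$ in $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the definition and Lemma \ref{basic}(ii). Part (ii) follows from the Krull--Schmidt theorem, since the modules $T_i$ in (b) are indecomposable.

For (iii) it suffices to compare $\cF$ with the normal subsystem $\cF_0=O^{\ell'}(\cF)$. Suppose that $\cF$ is of linear type. By Proposition \ref{unique}, $\C_\cF(Z)$ is the fusion system of a product of groups $\GL_{n_i}(q_i)$ with $\ell\mid q_i-1$ and $n_i$ a power of $\ell$. These have no proper subsystem of index prime to $\ell$ by \cite{Rz}, and $O^{\ell'}$ commutes with products. So $\C_{\cF_0}(Z)=\C_\cF(Z)$, and (i) applies.

Conversely, let $\cF_0$ be of linear type, with Young pair $(T,Y)$. Then (a) holds for $\cF$, and $Y$ is normal of index prime to $\ell$ in $\C_W(Z)$, where $W=\Aut_\cF(T)$. An element of $\C_W(Z)$ permutes the non-trivial factors $\fS_{n_i}$ of $Y$. It normalizes each of them, because it fixes the distinct lines $[V,\fS_{n_i}]\cap Z$. As $n_i\neq6$, it acts on $Y$ as an inner automorphism.

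Now let $w\in\C_W(Z)$ be an $\ell'$-element centralizing $Y$. Then $[V,w]$ is $Q$-stable and meets $Z=\C_V(Q)$ trivially. Hence $[V,w]=1$ and $w=1$. It follows that $\C_W(Z)/Y$ is an $\ell$-group, so it is trivial.
\end{proof}

\begin{lemma}\label{cliff}
Let $H$ be a normal subgroup of a finite group $G$ such that $G/H$ is an abelian $\ell'$-group. Let $b$ be a block of $G$ covering a block $c$ of $H$. Then $b$ is of linear type if and only if $c$ is.
\end{lemma}

\begin{proof}
By the Fong--Reynolds reduction we may assume that $c$ is $G$-stable. Choose compatible Brauer pairs $(R,e_R)$ of $b$ and $(R,f_R)$ of $c$, for $R$ in a common defect group $D$, so that $e_R$ covers $f_R$. By \cite[Section 3]{KS}, conjugation by $G$ between the pairs $(R,f_R)$ defines a saturated fusion system $\hat\cF$ on $D$ which contains the fusion systems of $b$ and of $c$.

Let $g\in\N_G(R,f_R)$ be an $\ell$-element. Then $g\in H$. The linear characters of $G/H$ permute the blocks of $\C_G(R)$ covering $f_R$ transitively, and this action commutes with $g$. The number of these blocks is prime to $\ell$, so $g$ fixes one and hence all of them. Thus both fusion systems have index prime to $\ell$ in $\hat\cF$, and Lemma \ref{ops}(iii) applies.
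\end{proof}

Inflating a block along a quotient by a central $\ell'$-subgroup does not change its fusion system. So Lemma \ref{cliff} also applies to homomorphisms with central $\ell'$-kernel and abelian $\ell'$-cokernel.

\begin{proof}[Proof of Theorem \ref{final}]
By Proposition \ref{inv} it suffices to show that $B$ is of linear type. In types $G_2$, $F_4$ and ${}^3D_4$ we have $\ell\geq5$ and the Sylow $\ell$-subgroups are abelian, so we exclude these types.

If $\G$ is simple, Lemma \ref{cliff} allows us to assume that it is simply connected. Choose a regular embedding $\G\hookrightarrow\Gt$, with $\Gt=\GL_n$ in type $A$. The direct product of $\G^F$ with the Sylow $\ell$-subgroup of $\Z(\Gt)^F$ is normal in $\Gt^F$ with abelian $\ell'$-quotient. If $\G=\GL_n$, put $\Gt=\G$. By Lemmas \ref{ops}(ii) and \ref{cliff}, it is enough to prove that every block $b$ of $\Levi^F$ is of linear type, for every $F$-stable Levi subgroup $\Levi$ of $\Gt$. We use induction on $\dim\Levi$.

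Let $b$ belong to the Lusztig series of the semisimple $\ell'$-element $s$ of the dual group $\Levi^*$. The centre of $\Levi$ is connected, so $\C_{\Levi^*}(s)$ is connected. If it lies in a proper Levi subgroup, then by \cite[Theorem 7.7]{BDR} the block $b$ has the Brauer category of a block of a proper Levi subgroup of $\Levi$. The extension hypothesis discussed in \cite{Ru} is vacuous here. So we may assume that $s$ is isolated.

Let $D$ be a defect group of $b$ and $Z=\Omega(\Z(D))$. Since $\ell$ is good and $[\Levi,\Levi]$ is simply connected, $\C_\Levi(Z)$ is a Levi subgroup, see \cite[Proposition 13.16]{CE}. By Lemma \ref{ops}(i) we may assume that $Z$ is central in $\Levi$.

Following \cite[Chapter 22]{CE}, write $\Levi=\M\K$. Here $\M$ is generated by $\Z(\Levi)$ and by those $F$-orbits of simple components whose group of fixed points is $\SL_n(\varepsilon q^f)$ with $\ell\mid\gcd(n,q^f-\varepsilon)$. The group $\K$ is the product of the other components, and $\Z(\K^F)$ is an $\ell'$-group. The map $\M^F\times\K^F\to\Levi^F$ has central $\ell'$-kernel and abelian $\ell'$-cokernel. We may therefore replace $b$ by a covered block $b_1\otimes b_2$ with defect group $D=D_1\times D_2$.

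Since $\Omega(\Z(D_2))\leq Z$ is central in $\K^F$, we have $D_2=1$. Since $\M$ is of type $A$ and $s$ is isolated, the image of $s$ in $\M^*$ is central. So $b_1$ is a twist of a unipotent block by a linear character. By the conditions $\ell\mid q^f-\varepsilon$, the only unipotent block of $\M^F$ is the principal block, see \cite[Chapter 21]{CE}. It remains to show that the fusion system of the group $\M^F$ is of linear type.

In type $A$, the group $\M^F$ is a direct product of an abelian group and groups $\GL_n(\varepsilon q^f)$ with $\ell\mid q^f-\varepsilon$, and we are done. In the other types $\ell\nmid|\Z(\G)|$. By Lemmas \ref{ops}(ii) and \ref{cliff} we may then replace $\M$ by $(\M\cap\G)^\circ$, and in types $B$ and $D$ by its image in the special orthogonal group. In types $B$, $C$ and $D$ the group $\M^F$ is again such a direct product.

Finally, let $\G$ be of type $E$ and suppose that $\M$ is not a torus. As $\ell$ is good, comparing ranks shows that $[\M,\M]^F=\SL_\ell(\varepsilon q)$ and $\dim\Z(\M)<\ell-1$. Let $\T$ be the maximal torus of $\M$ containing the diagonal torus of $\SL_\ell(\varepsilon q)$, and let $\Lambda$ be its cocharacter lattice tensored with $\mathbb{Z}_\ell$. Then $F$ acts on $\Lambda$ as $\varepsilon q\varphi$, where $\varphi$ has finite order and fixes the roots and coroots. The bound on $\dim\Z(\M)$ shows that this order is prime to $\ell$. Thus $\Lambda=\Lambda^\varphi\oplus\Lambda_1$, where $F-1$ is invertible on $\Lambda_1$ and the Weyl group $\fS_\ell$ acts trivially on $\Lambda_1$. The Sylow $\ell$-subgroup $T$ of $\T^F$ is isomorphic to $\Lambda^\varphi/(q-\varepsilon)\Lambda^\varphi$. It has index $\ell$ in a Sylow subgroup of $\M^F$.

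The derived group of $\M$ is simply connected and $\Z(\M)/\Z^\circ(\M)$ is an $\ell'$-group. So the first fundamental coweight of $\SL_\ell$ lifts to $\Lambda^\varphi$, and the first fundamental weight lifts to its dual. Their $\fS_\ell$-orbits $y_1,\dots,y_\ell$ and $x_1,\dots,x_\ell$ satisfy $\langle x_i,y_j\rangle=\delta_{ij}+c$ for some $c\in\mathbb{Z}_\ell$. This matrix has determinant $1+c\ell$, which is a unit. Hence $\Lambda^\varphi$ is the direct sum of the permutation lattice and a trivial lattice. This proves (b).

For (a), an elementary abelian subgroup not contained in $T$ is generated by central elements of $\M$ and one further element $x$. In $\M$, the element $x$ is conjugate to some $t\in\T$ whose $\fS_\ell$-orbit is $F$-stable. The component of $t$ in $\Lambda_1/\ell\Lambda_1$ is then fixed by $F$, so it is trivial and $t\in T$. As $\C_\M(t)$ is connected, $x$ and $t$ are conjugate in $\M^F$. This proves (a) and completes the proof.
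\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} J. L. Alperin and P. Fong, Weights for symmetric and general linear groups, \emph{J. Algebra} 131 (1990).

\bibitem{AGMV} K. Andersen, J. Grodal, J. M{\o}ller and A. Viruel, The classification of $p$-compact groups for $p$ odd, \emph{Ann. of Math.} 167 (2008).

\bibitem{An} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Springer, 1974.

\bibitem{AKO} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion systems in algebra and topology}, Cambridge University Press, 2011.

\bibitem{BCB} D. Benson and W. Crawley-Boevey, A ramification formula for Poincar\'e series, and a hyperplane formula for modular invariants, \emph{Bull. London Math. Soc.} 27 (1995).

\bibitem{BGH} D. Benson, J. Grodal and E. Henke, Group cohomology and control of $p$-fusion, \emph{Invent. Math.} 197 (2014).

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, Derived categories and Deligne--Lusztig varieties II, \emph{Ann. of Math.} 185 (2017).

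\bibitem{BLO} C. Broto, R. Levi and B. Oliver, The homotopy theory of fusion systems, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem{CE} M. Cabanes and M. Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge University Press, 2004.

\bibitem{DMW} W. Dwyer, H. Miller and C. Wilkerson, Homotopical uniqueness of classifying spaces, \emph{Topology} 31 (1992).

\bibitem{Et1} A. Eteve, Jordan decomposition, categorical traces and Deligne--Lusztig theory, arXiv:2501.04113.

\bibitem{Et2} A. Eteve, Generic unipotent representations of finite reductive groups, arXiv:2611.16014.

\bibitem{GMR} D. Garc\'ia-Lucas, L. Margolis and \'A. del R\'io, Non-isomorphic $2$-groups with isomorphic modular group algebras, \emph{J. Reine Angew. Math.} 783 (2022).

\bibitem{KS} R. Kessar and R. Stancu, A reduction theorem for fusion systems of blocks, \emph{J. Algebra} 319 (2008).

\bibitem{KLZ} S. K\"onig, Y. Liu and G. Zhou, Transfer maps in Hochschild (co)homology and applications to stable and derived class invariants and the Auslander--Reiten conjecture, \emph{Trans. Amer. Math. Soc.} 364 (2012).

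\bibitem{Li1} M. Linckelmann, Quillen stratification for block varieties, \emph{J. Pure Appl. Algebra} 172 (2002).

\bibitem{Li2} M. Linckelmann, Hochschild and block cohomology varieties are isomorphic, \emph{J. London Math. Soc.} 81 (2010).

\bibitem{OT} T. Okuyama and Y. Tsushima, Local properties of $p$-block algebras of finite groups, \emph{Osaka J. Math.} 20 (1983).

\bibitem{OR} B. Oliver and A. Ruiz, Reduced fusion systems over $p$-groups with abelian subgroup of index $p$: III, arXiv:1708.08710.

\bibitem{Pu1} L. Puig, Nilpotent blocks and their source algebras, \emph{Invent. Math.} 93 (1988).

\bibitem{Pu2} L. Puig, \emph{On the local structure of Morita and Rickard equivalences between Brauer blocks}, Birkh\"auser, 1999.

\bibitem{Qu} D. Quillen, The spectrum of an equivariant cohomology ring I, II, \emph{Ann. of Math.} 94 (1971).

\bibitem{Ri} J. Rickard, Derived equivalences as derived functors, \emph{J. London Math. Soc.} 43 (1991).

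\bibitem{RS} K. Roggenkamp and L. Scott, Isomorphisms of $p$-adic group rings, \emph{Ann. of Math.} 126 (1987).

\bibitem{Ru} L. Ruhstorfer, On the Bonnaf\'e--Dat--Rouquier Morita equivalence, arXiv:1812.07354.

\bibitem{Rz} A. Ruiz, Exotic normal fusion subsystems of general linear groups, \emph{J. London Math. Soc.} 76 (2007).

\end{thebibliography}

\end{document}
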